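\documentclass[a4paper,12pt]{article}
\usepackage{times,amsfonts,amssymb,amsmath,amsthm,fullpage}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\ints}{{\mathbb Z}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Open problem}

\begin{document}

\title{From Abelian to Subword Complexity:\\ the Exponent $5/11$ in the $k$-Deck Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two words are $k$-binomially equivalent if every word of length at most $k$ occurs equally often in both as a scattered subword. For $k=1$ this is Abelian equivalence. The $k$-deck problem asks how large $k$ must be for the relation to become equality on words of length $n$. The best bounds in the literature have had order $\sqrt n$ since 1997. We prove that $k=n^{5/11+o(1)}$ suffices, for all words over all alphabets. Hence the $k$-binomial complexity of every infinite word coincides with its subword complexity up to length $k^{11/5-o(1)}$. For words with real exponents the order $\sqrt n$ is optimal, and the proof accordingly uses arithmetic, in the form of bounds for integer points on plane curves.
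\end{abstract}

\section{Introduction}

The subword complexity of an infinite word counts its factors of each length, and its Abelian complexity counts their Parikh vectors. Richomme, Saari and Zamboni \cite{RSZ} began the systematic comparison of these two functions. They also pointed to the refinement of Parikh vectors obtained by counting scattered subwords. This paper is about how much of that refinement is needed to pass from one complexity to the other.

For finite words $x$ and $v$, let $\binom xv$ be the number of occurrences of $v$ as a scattered subword of $x$. We call $x$ and $y$ {\it $k$-binomially equivalent}, and write $x\sim_k y$, if $\binom xv=\binom yv$ whenever $|v|\le k$. The {\it $k$-binomial complexity} of an infinite word, introduced by Rigo and Salimov \cite{RS}, counts its factors of each length up to $\sim_k$. For $k=1$ it is the Abelian complexity, and as $k$ grows it increases to the subword complexity. The speed of this convergence is governed by an old question, known as the {\it $k$-deck problem}.

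\begin{ques}[Kalashnik, \cite{Kal}]
What is the least $k=k(n)$ such that $x\sim_k y$ implies $x=y$ for all words $x,y$ of length $n$?
\end{ques}

Early upper bounds were linear in $n$ (see \cite{MMSSS}), and Scott \cite{Scott} obtained $O(\sqrt{n\log n})$. The best known orders of magnitude are the following.

\begin{thm}\label{known}
The function $k(n)$ satisfies:
\begin{itemize}
\item (Krasikov and Roditty, \cite{KR}) $k(n)\le\lfloor\frac{16}{7}\sqrt n\rfloor+5$.
\item (Dud\'\i k and Schulman, \cite{DS}) $k(n)\ge \exp(c\sqrt{\log n})$ for some $c>0$ and all large $n$.
\end{itemize}
\end{thm}

\noindent Foster and Krasikov \cite{FK} improved the constant $16/7$. See \cite{NP} for a recent account of these bounds, and \cite{AAH} for restricted classes of words. We prove:

\begin{thm}\label{main}
For every $\varepsilon>0$ there is $k_0$ such that, for $k\ge k_0$, any two distinct $k$-binomially equivalent words have length greater than $k^{11/5-\varepsilon}$. Equivalently,
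\[k(n)\le n^{5/11+o(1)}.\]
\end{thm}

\begin{cor}
Let $k\ge k_0(\varepsilon)$. For every infinite word, and so for every minimal subshift, the $k$-binomial complexity and the subword complexity agree at all lengths $n\le k^{11/5-\varepsilon}$.
\end{cor}

There are two obstructions at $\sqrt n$. First, the proofs in \cite{Scott,KR,FK} use only the power sums of the positions of one letter. By the pigeonhole principle, the first $k$ of these sums coincide for some distinct binary words of length $O(k^2\log k)$. Second, Theorem~\ref{main} is false if runs of a letter may have real lengths at least $1$, even when all binomial coefficients are used (Remark~\ref{uhrig}).

Our proof starts from a short pair $x\sim_k y$ and marks some positions of $x$ and $y$, in such a way that weighted sums over the marks still agree. We then make the marks sparser until a Chebyshev polynomial gives a contradiction. This last step goes back to \cite{KR,BEK}. The idea of combining it with the sparse set of occurrences of a factor comes from the work of Robson \cite{Rob} and Chase \cite{Chase} on separating words by automata. An automaton can recognize a factor directly, whereas scattered subwords cannot, so here the marks are produced by dimension counting (Section~\ref{sec:mark}). In Sections~\ref{sec:gaps} and~\ref{sec:sparse} we show that the gaps next to the marks can be made constant. In Section~\ref{sec:proof} we show that short constant gaps come from periodic factors, and we replace these by their endpoints. The method does not reach the bound $n^{o(1)}$, which remains open.

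\section{Generalities}

It suffices to treat the alphabet $\{a,b\}$. Indeed, sending one letter to $a$ and all others to $b$ preserves $\sim_k$, and the letter can be chosen so that two given distinct words stay distinct.

Throughout, $k$ tends to infinity, and $A\lesssim B$ means $A\le k^{o(1)}B$. We put $\mu=\exp(4\sqrt{\log k})$, so that $\mu\lesssim1$.

Map the free group on $a,b$ to noncommutative power series by $a\mapsto1+a$, $b\mapsto 1+b$. The coefficient of $v$ in the image of $g$ is denoted by $\binom gv$; for a word $g$ it has its previous meaning. This extends $\sim_j$ to a congruence on the group, and the binomial series defines rational powers $u^s$. Let $\V_j$ be the $\Q$-span of the functions $g\mapsto\binom gv$ with $|v|\le j$. Its elements are said to have {\it degree} at most $j$. The function $t=\binom{\cdot}{a}+\binom{\cdot}{b}$ has degree $1$ and gives the length of a word. We use the following standard facts (see \cite[Chapter 6]{Lot}). Let $G\in\V_j$.
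\begin{enumerate}
\item[(P1)] $\V_i\V_j\subseteq\V_{i+j}$.
\item[(P2)] For fixed $u$, the function $G(gu)-G(g)$ has degree at most $j-1$. Also $G(g^{-1}g')$ is a sum of products $G_1(g)G_2(g')$ with $G_1,G_2\in\V_j$.
\item[(P3)] $G(gu^s)$ is a polynomial in $s$ of degree at most $j$.
\item[(P4)] There is $F\in\V_{j+1}$ with $F(1)=0$, $F(ga)-F(g)=G(g)$ and $F(gb)=F(g)$, obtained by replacing each $\binom gv$ by $\binom g{va}$. The same holds with $a$ and $b$ exchanged.
\end{enumerate}
By Theorem~\ref{known}, for large $j$,
\begin{equation}\label{KR}
\text{distinct words of length at most $j^2/6$ are not $j$-binomially equivalent.}
\end{equation}

We say that $G$ has {\it size} at most $c$ if it is integer valued, has degree at most $c$, and satisfies $|G(g)|\le(k+\|g\|)^c$, where $\|g\|$ is the reduced length of $g$. Sizes add under multiplication. They change by a bounded factor under (P4), under sums of $k^{O(1)}$ terms, and under right translation by an element of length $k^{O(1)}$.

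For a finite family $Y$ of words, let $\V_j|Y$ be the space of restrictions to $Y$, and let $\rk_jY$ be its dimension. Recall Siegel's lemma: an integer matrix with $D$ columns, rank $r<D$ and entries bounded by $H$ has a nonzero integer kernel vector with entries at most $(DH)^{r/(D-r)}$ \cite[Section 2.9]{BG}.

\begin{lemma}\label{siegel}
Let $Y$ be a nonempty family of at most $k^3$ words of length at most $k^3$.
\begin{enumerate}
\item[(a)] For each $J_0\ge1$ there is $J=20^iJ_0\le\mu J_0$ with $\rk_{20J}Y\le\mu\rk_JY$.
\item[(b)] Suppose the elements of $\V_J|Y$ vanishing on $Y'\subseteq Y$ form a space of dimension at least $\rk_JY/(2\mu)$. Then some function of size $O(\mu J)$ vanishes on $Y'$ but not on $Y$.
\item[(c)] Suppose $Y$ is partitioned into supports of elements of $\V_J|Y$. Then there is a function of size $\lesssim J$ whose support in $Y$ is nonempty and contained in one part.
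\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) holds because all ranks lie between $1$ and $k^3$. For (b), apply Siegel's lemma to a basis of $\V_J|Y$ consisting of binomial coefficients.

For (c), divide the parts into two groups, as equal in number as possible, with unions $Y_1$ and $Y_2$. By (a), choose $J\le J'\le\mu J$ with $\rk_{2J'}Y\le\mu\rk_{J'}Y$. We may assume $\rk_{J'}Y_1\ge\frac12\rk_{J'}Y$. If $f\in\V_J|Y$ has support $Y_1$, then $f\V_{J'}|Y$ has dimension $\rk_{J'}Y_1$. So (b) gives a function of size $O(\mu^2J)$ with nonempty support in $Y_1$. Replace $Y$ by this support, repeat $O(\log k)$ times, and multiply the functions obtained.
\end{proof}

The next lemma is a linear form of Petridis' proof of Pl\"unnecke's inequality \cite{Pet}. A product of spaces of functions means the span of the products.

\begin{lemma}\label{petridis}
Let $W\ne0$, $A$ and $A'$ be spaces of rational functions on a finite set, with $1\in A'$ and $\dim WA\le\rho\dim W$, where $\rho>0$. Then some subspace $X\subseteq W$ satisfies $\dim X\ge\frac12\dim W$ and $\dim XAA'\le2\rho\dim WA'$.
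\end{lemma}

\begin{proof}
Choose $X$ to maximize $2\rho\dim X-\dim XA$. Comparison with $W$ gives the first inequality. For $X'\subseteq X$ we have $\dim XA-\dim X'A\le2\rho(\dim X-\dim X')$. Take a basis $f_1,f_2,\ldots$ of $A'$ consisting of functions without zeros, and let $X_i=\{\xi\in X:\xi f_i\in\sum_{l<i}Xf_l\}$. The $i$th term increases the dimension of $\sum_lXf_l$ by $\dim X-\dim X_i$. It increases that of $\sum_lXAf_l$ by at most $\dim XA-\dim X_iA$. Sum over $i$.
\end{proof}

Finally we collect what is needed about integer points.

\begin{theorem}\label{points}
Let $q\in\Q[X,Y]$ be irreducible of degree $\delta$, and let $N$ be the number of its zeros in $\ints^2\cap[-H,H]^2$, where $H\ge3$.
\begin{itemize}
\item (Bombieri and Pila, \cite{BP}) $N=O_{\delta,\varepsilon}(H^{1/\delta+\varepsilon})$.
\item (Binyamini, Cluckers and Novikov, \cite{BCN}) $N\le C\delta^2H^{2/\delta}(\log H)^{C}$, with $C$ absolute.
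\item (see Heath-Brown, \cite[Theorem 3]{HB}) If $\delta=2$ and the quadratic part of $q$ is nondegenerate, then $N=O_\varepsilon(H^\varepsilon)$.
\end{itemize}
\end{theorem}

\noindent If $q$ is not absolutely irreducible, these bounds follow from $N\le\delta^2$. In the last item the coefficients do not matter, since a conic through five of the points has an integer equation with coefficients $H^{O(1)}$.

\section{Markings of a Short Pair}\label{sec:mark}

Suppose that Theorem~\ref{main} fails. Then for some fixed $0<\eta<1/100$ and infinitely many $k$ there are distinct words $x\sim_ky$ of length
\[n=O(k^{11/5-3\eta}).\]
Implied constants may depend on $\eta$. After cancellation, $x$ and $y$ have different first letters and different last letters. Put $\kappa=\lfloor k/(10\log k)\rfloor$. If two nonempty proper prefixes of $x$ and $y$ are $(k-\kappa)$-binomially equivalent, so are the complementary suffixes. In that case pass to the shorter of these two pairs, replace $k$ by $k-\kappa$, and cancel again. The length is at least halved each time, so $k$ loses at most half of its value. We may therefore assume that $\kappa$ has order $k/\log k$ and that
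\begin{equation}\label{nocut}
\text{no nonempty proper prefixes of $x$ and $y$ are $(k-\kappa)$-binomially equivalent.}
\end{equation}

Put $d=\lceil k^{4/5}\rceil$, and call a function {\it small} if it has size $\lesssim d$. Each construction below will be applied a bounded number of times, so its $k^{o(1)}$ losses are harmless.

A {\it position} is a pair $m=(z,i)$ with $z\in\{x,y\}$ and $0\le i<n$. Let $g(m)$ be the prefix of $z$ of length $i$, and let $s(m)$ be $1$ for $z=x$ and $-1$ for $z=y$. Positions are compared only within the same word.

A {\it marking} is a nonempty set $M$ of positions, called {\it marks}, with a small {\it weight} $\omega$ which is nonzero at every $g(m)$, $m\in M$. We require, for some $d\le c\lesssim d$:
\begin{enumerate}
\item[(M1)] There is a linear map $G\mapsto F_G$, taking small functions to small functions, such that $\deg F_G\le\deg G+c$ and
\[F_G(g(m))=\sum_{m'\in M,\ m'<m}(\omega G)(g(m'))\qquad(m\in M).\]
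\item[(M2)] $\sum_{m\in M}s(m)(\omega G)(g(m))=0$ whenever $\deg G\le k-c$.
\end{enumerate}
If $f$ is small and does not vanish on all of $M$, then the marks where $f\ne0$ form a marking with weight $\omega f$. We call it a {\it restriction} of $M$.

\begin{lemma}\label{pattern}
There are a word $P$ of length $d$ and a marking which consists of all the occurrences of $P$ at which its weight is nonzero.
\end{lemma}

\begin{proof}
Let $Q_j$ be the restriction of $\V_j$ to all $2n$ positions. Then $j\le\dim Q_j\le2n$ for $j<n$. Hence we can choose $j$ of order $d\log^4k$ with
\[\beta:=\dim Q_{j+1}-\dim Q_j+4=O\bigl(\dim Q_j/(d\log^3k)\bigr).\]
The {\it defect} of an invertible operator $L$ is the codimension in $Q_j$ of $Q_j\cap L^{-1}Q_j$. It is subadditive under products and is unchanged by inversion.

Let $D$ multiply a function by $1$ or $-1$ according to the letter at each position, and let $T$ be the cyclic shift within each word. By (P4), every element of $Q_j+DQ_j$ is the sequence of increments of a function of degree at most $j+1$. So this space has dimension at most $\dim Q_{j+1}+2$. By (P2) it contains $TQ_j$, up to the values at the two last positions. Thus $D$ and $T$ have defect at most $\beta$.

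For $I\subseteq\{0,\ldots,d-1\}$ the operator $\prod_{i\in I}T^iDT^{-i}$ is multiplication by a function $\epsilon_I$ with values $\pm1$. After cancellation it is a product of at most $3d$ operators $D,T^{\pm1}$. Therefore the elements of $Q_j$ supported on $\{\epsilon_I=1\}$, together with those supported on $\{\epsilon_I=-1\}$, span a subspace of codimension at most $3d\beta$. Their common zero set $Z_I$ has $\rk_jZ_I\le3d\beta$.

By a random choice, $O(\log k)$ of the functions $\epsilon_I$ distinguish all the different cyclic factors of length $d$. Let $Z$ be the union of the corresponding sets $Z_I$ and of the last $d$ positions of each word. Then $\rk_jZ\le\frac12\dim Q_j$. By Lemma~\ref{siegel}(b), some small function has nonempty support $S$ disjoint from $Z$.

Within $S$, the occurrences of a given word of length $d$ form the support of a product of $O(\log k)$ elements of $Q_j$, one for each $I$. Lemma~\ref{siegel}(c) now gives a small $\omega$ whose support among all positions is a nonempty set of occurrences of one word $P$. Apply (P4) to $\omega G$ and the first letter of $P$. This gives (M1), and (M2) follows from $F_G(x)=F_G(y)$.
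\end{proof}

If $P$ has a short period, its occurrences need not be sparse. The next construction replaces periodic stretches of marks by their ends.

Let $M$ be a marking and $u$ a nonempty word of length $O(k)$. Two marks belong to the same {\it $u$-class} if the factor between them is a power of $u$. Assume that each $u$-class consists of consecutive marks. Cut a class between consecutive marks with prefixes $g$ and $gu^i$ whenever $\omega(gu^l)\ne0$ for some $0<l<i$. The resulting pieces are the {\it $u$-runs}.

Let $e\ge1$ be least such that $\omega(gu^{-e})\ne0$ for the prefix $g$ of the first mark of some run, or $\omega(gu^e)\ne0$ for the prefix $g$ of the last mark of some run. By (P3), $e\le\deg\omega+1$. Put
\[\Omega(g)=\omega(g)\,\omega(gu^{-e}).\]
To the first mark $m$ of each run attach an {\it entry}, with {\it type} $\sigma=1$ and {\it point} $p=g(m)$. To the last mark $m$ attach an {\it exit}, with type $\sigma=-1$ and point $p=g(m)u^e$. Discard those for which $\Omega(p)=0$. What remains is nonempty, and is called the {\it $u$-boundary} of $M$, with weight $\Omega$. It is ordered by runs, with the entry of a run before its exit.

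A {\it system} is a marking or a boundary, and its elements are again called marks. The marks of a marking count as entries, with $p=g(m)$ and $\Omega=\omega$. Functions are always evaluated at the points of the marks, and restrictions are defined as before. The {\it time} of a mark is $t(p)$. Since $e|u|\lesssim dk$ and $n>k^2/6$, times lie in $[0,2n]$. At most four marks have a given time.

Each mark has two sides. The {\it outer} side of an entry is the side before it, and that of an exit is the side after it. The other side is {\it inner}. For a side, let $\Sigma_G$ be the sum of $\sigma\Omega G$ over the marks of the same word preceding that side. At every mark the inner value of $\Sigma_G$ is the outer value plus $\Omega G$. Enlarging $c\lesssim d$, we assume that $\deg\Omega\le c$ and consider the condition
\begin{equation}\label{star}
\text{the outer values of $\Sigma_G$ are given by a function of degree at most $\deg G+c$.}
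\end{equation}
A marking satisfies it for all $G$.

\begin{lemma}\label{boundary}
For a suitable $c\lesssim d$, the $u$-boundary has the following properties.
\begin{enumerate}
\item[(a)] $\sum s\sigma\Omega G=0$, summed over its marks, whenever $\deg G\le k-c$.
\item[(b)] If a restriction has marks of only one type, their positions form a marking.
\item[(c)] Let $J\lesssim d$. Either \eqref{star} holds for all $G\in\V_J$, or some restriction of $M$ consists of last marks of runs.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $G'(g)=\omega(gu^{-e})G(g)-\omega(gu^e)G(gu^e)$, so that
\[(\omega G')(g)=(\Omega G)(g)-(\Omega G)(gu^e).\]
Consider a run from $g$ to $gu^r$. The weight $\omega$ vanishes at its unmarked points $gu^i$. So the sum of $\omega G'$ over the run is
\[\sum_{0\le i<e}(\Omega G)(gu^i)-\sum_{r<i\le r+e}(\Omega G)(gu^i)=(\Omega G)(g)-(\Omega G)(gu^{r+e}),\]
by the minimality of $e$. Now (M2) gives (a). By (M1), the outer value of $\Sigma_G$ is $F_{G'}(g)$ at an entry with prefix $g$, and $(F_{G'}+\omega G')(g)$ at an exit with prefix $g$. This gives (b), after translation by $u^e$ in the case of exits.

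For (c), put
\[D_G(g)=\omega(gu^e)\Bigl(F_{G'}(gu^e)-F_{G'}(g)-\sum_{0\le i<e}(\omega G')(gu^i)\Bigr).\]
If a mark with prefix $g$ is not last in its run and $\omega(gu^e)\ne0$, then $gu^e$ is a mark of the same run, by minimality of $e$. So $D_G$ vanishes at all marks which are not last in their runs. If it also vanishes at the last marks, then the outer value of $\Sigma_G$ is $F_{G'}(p)$ for both types, which is \eqref{star}. If this fails for some $G\in\V_J$, it fails for a binomial coefficient. Then $D_G$ is small, and we restrict $M$ by it.
\end{proof}

An entry and an exit of the same word never have the same point. Otherwise the factor between their positions would be $u^e$, with $\omega$ vanishing at the intermediate powers, and no cut would have been made there. So if they have the same time, \eqref{KR} shows that they are separated by a function of degree $O(\sqrt{e|u|})=o(\kappa)$.

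\begin{lemma}\label{rank}
In any system, let $Y\neq\emptyset$ be the support of a function $f$.
\begin{enumerate}
\item[(a)] If $\deg f\le\kappa/2$, then at least $\kappa/4$ different times occur in $Y$.
\item[(b)] If $\deg f\le\kappa/4$, then $\rk_jY\lesssim j|Y|/k$, uniformly for $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (a) fails. Multiply $f$ by a polynomial in $t$, and by at most two of the separating functions just described. We obtain $f'$, of degree at most $3\kappa/4+o(\kappa)$, whose support is nonempty, has a single time, and contains at most one mark of each word. We have $\sum s\sigma\Omega f'G=0$ for all $G\in\V_{k-\kappa}$. Taking $G=1$ shows that there are two marks, with opposite values of $s\sigma\Omega f'$. Their points are then $(k-\kappa)$-binomially equivalent. Hence $\Omega f'$ has the same value at both, and they have the same type. So the prefixes at their positions are equivalent too. By \eqref{nocut} these prefixes are empty. But every system we use comes from Lemma~\ref{pattern}, so both $x$ and $y$ would begin with $P$, which is false.

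For (b), let $E(Y')$ be the space of elements of $\V_j|Y$ supported in $Y'$. Choose a nonempty $Y'$ maximizing $\rho=\dim E(Y')/|Y'|$. Then $\rk_jY\le\rho|Y|$, and each $Y''\subseteq Y'$ satisfies
\[\rk_jY''\ge\dim E(Y')-\dim E(Y'\setminus Y'')\ge\rho|Y''|.\]
If $|Y''|\ge2/\rho$, some element of $\V_j$ therefore vanishes on a proportion at least $\rho/2$ of $Y''$, but not on all of it. Start from a nonzero element of $E(Y')$ and multiply by such functions. We reach a function of degree $\deg f+O(j\rho^{-1}\log k)$ with a nonempty support of fewer than $2/\rho$ marks. By (a), $\rho=O(j\log k/\kappa)$.
\end{proof}

\section{Gaps Between Consecutive Marks}\label{sec:gaps}

For a mark of a system, let $\lambda_{\rm in}$ be the time of its neighbour on the inner side minus its own time. Define $\lambda_{\rm out}$ likewise. The sign of $\lambda_{\rm in}$ is the type of the mark. When we pass to a restriction, these functions still refer to neighbours in the original system.

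\begin{theorem}\label{law}
Consider a system with $N\lesssim n/d$ marks which satisfies \eqref{star} for $\deg G\le20c\mu^3$. It has a restriction $S$, containing no first or last mark of a word, such that for $\lambda=\lambda_{\rm in}$ and for $\lambda=\lambda_{\rm out}$:
\begin{enumerate}
\item[(a)] There is a function $\chi$ without zeros on $S$ such that, for every polynomial $q$ of degree at most $d$, the product $\chi\, q(t,\lambda)$ agrees on $S$ with a function of degree $\lesssim d$.
\item[(b)] The points $(t,\lambda)$ of the marks of $S$ lie on one line or one parabola.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Q_j$ be the restriction of $\V_j$ to the marks. Regard $B_j=Q_j\oplus Q_j$ as a space of functions on the sides, outer and inner. Let $\iota$ be the involution which exchanges the facing sides of consecutive marks and fixes the extreme sides. Write $G^\iota=G\circ\iota$, and put
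\[\A_j=\{G\in B_j:G^\iota\in B_j\}.\]
Then $\A_i\A_j\subseteq\A_{i+j}$.

\smallskip\noindent{\bf Step 1: $\A_j$ has small codimension.}
Choose $Z\in\V_c$ which separates all pairs of consecutive marks that $\V_c$ separates. A pair which is not separated consists of an exit followed by an entry with the same time. The factor between their positions is $c$-binomially equivalent to $u^e$ and differs from it, so it is longer than $c^2/6$. Hence $Z=Z^\iota$ on only $E=O(n/c^2)=o(d)$ sides.

Let $W$ be the space of $\iota$-invariant elements of $B_{j-c}$. By \eqref{star} it contains $\Sigma_G$ for $G\in\V_{j-2c}$, and $\Sigma_G$ determines $G$ on the marks. Thus $\dim W\ge\dim Q_{j-2c}$, and the subspace $W+ZW$ of $B_j$ has dimension at least $2\dim Q_{j-2c}-E$.

Suppose that $G\in B_{j-c}$ satisfies $G=w_1+Zw_2$ and $ZG=w_3+Zw_4$ with all $w_i\in W$. Wherever $Z\ne Z^\iota$ we have
\[w_4-Zw_2=\frac{ZG-Z^\iota G^\iota}{Z-Z^\iota}-Z\,\frac{G-G^\iota}{Z-Z^\iota}=G^\iota.\]
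Choose the $w_i$ linearly in $G$, and impose this equality at the $E$ remaining sides. Then $G\in\A_j$. Counting conditions gives
\[\dim B_j-\dim\A_j\le6(\dim Q_j-\dim Q_{j-2c})+3E.\]

By Lemma~\ref{siegel}(a), choose $c\mu^2\le J\le2c\mu^3$ with $\dim Q_{20J}\le\mu\dim Q_J$. By Lemma~\ref{rank}(a), $\dim Q_J\ge J$. Averaging, we find even integers $j_1\in[J,2J]$ and $j_2\in[3J,4J]$ for which $\A_{j_1}$ and $\A_{j_2}$ have codimension $o(\dim Q_J)$.

\smallskip\noindent{\bf Step 2: a common denominator.}
Let $r=(j_1+j_2)/2$. Each linear form $\ell$ on $B_{2r}$ vanishing on $\A_{2r}$ gives a bilinear form $\ell(GG')$ on $B_r$. Choose $\ell_0$ for which this form has maximal rank, and let $K$ be its kernel. Then every $\ell$ vanishes on $KK$, since otherwise $\ell_0+\epsilon\ell$ would have larger rank for small $\epsilon\ne0$. (This observation is due to Flanders \cite{Fla}.) Hence $KK\subseteq\A_{2r}$.

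Since $\ell_0$ vanishes on $\A_{j_1}\A_{j_2}$, the space
\[K'=\{\varphi\in\A_{j_1}:\ell_0(\varphi B_{j_2})=0\}\]
has codimension $o(\dim Q_J)$ in $B_{j_1}$. For $\varphi\in K'$ we have $\varphi B_{r-j_1}\subseteq K$, and $r-j_1\ge J/2$. It follows that $(\varphi^\iota)^2(t^\iota)^i\in B_{2r}$ for $0\le i\le J/2$.

The functions $\varphi^\iota$ also form a subspace of $B_{j_1}$ of codimension $o(\dim Q_J)$. Choose $\varphi$ so that $\varphi^\iota$ vanishes only at their common zeros. Let $\chi$ be the product of $(\varphi^\iota)^2$ over the two sides of a mark. Then
\begin{equation}\label{conductor}
\chi\,q(t,\lambda_{\rm in},\lambda_{\rm out})\in Q_{13J}\qquad(\deg q\le J/2),
\end{equation}
where a missing neighbour gives the value $\lambda=0$. The zero set of $\chi$ has rank $o(\dim Q_J)$ in degree $j_1$. So $\chi Q_{j_1}\subseteq Q_{20J}$ has dimension at least $\frac12\dim Q_J$. By Lemma~\ref{siegel}(b) there is a restriction $S$ on which $\chi\ne0$. This proves (a).

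\smallskip\noindent{\bf Step 3: covering by curves.}
Fix $\lambda$, and put $D=\lfloor J/(20\log k)\rfloor$. Note that $N/k\lesssim k^{2/5-3\eta}$. Let $S'\subseteq S$ be the nonempty support of a polynomial in $(t,\lambda)$ of degree at most $D$. As long as some polynomial of degree at most $D$ vanishes on at least half of $S'$, but not on all of it, replace $S'$ by its support. This stops after at most $\log_2N$ steps. By \eqref{conductor} and Lemma~\ref{rank}, the final set has $|S'|\ge\kappa/4$, and the polynomials of degree at most $D$ span on it a space of dimension
\begin{equation}\label{hilbert}
\lesssim D|S'|/k.
\end{equation}

This is $o(D^2)$, so a nonzero polynomial $q$ of least degree vanishing on $S'$ has degree $\delta\le D$. It is irreducible, since in any factorization one factor vanishes on half of $S'$.

Suppose a polynomial not divisible by $q$, of degree $\delta'\le D$, vanishes on $S'$, with $\delta'$ least. Then the dimension in \eqref{hilbert} is at least $\delta\delta'/2$, while B\'ezout's theorem gives $|S'|\le4\delta\delta'$. This is impossible because $D\lesssim k^{4/5}$. So that dimension is at least $\delta D/2$, and
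\[\delta k\lesssim|S'|,\qquad \delta\lesssim k^{2/5}.\]
Apply Theorem~\ref{points} with $H=2n$. Its first item excludes $3\le\delta\le100$, its second excludes $\delta>100$, and its third shows that $q$ defines a line or a parabola.

Start with $S'=S$, and repeat the argument with the support of the product of the equations found so far. Each curve covers at least $\kappa/4$ new marks, so $S$ is covered by $\lesssim k^{2/5-3\eta}$ lines and parabolas. These meet each other in $o(d)$ points. Restrict $S$ by a small polynomial in $t$ to remove those points and the extreme marks; something remains, by Lemma~\ref{rank}(a). The curves now partition $S$ into supports of elements of $Q_{13J}$, by \eqref{conductor}. Lemma~\ref{siegel}(c) gives a restriction lying on one curve. Do this for each of the two choices of $\lambda$.
\end{proof}

\section{Sparse Markings}\label{sec:sparse}

A marking is {\it $\tau$-sparse} if every interval of length $\tau$ in $x$ or in $y$ contains $O(1)$ marks. Put $h=\lceil k^{4/5+\eta}\rceil$, so that small functions have size $o(h)$. We begin with a form of the Chebyshev argument of \cite{KR,BEK}.

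\begin{lemma}\label{edge}
Let $\nu$ be a nonzero integer-valued function on $\ints\cap[0,2n]$, with $|\nu|\le k^{O(h)}$, which is orthogonal to all polynomials of degree at most $\kappa$. Let $t_1<\cdots<t_r$ be its support, and put $T=t_r-t_1$. Then $r>\kappa$, and for $h\le i\le\kappa/2$,
\[t_i-t_1=O\bigl((i\log k/\kappa)^2\,T\bigr).\]
The same holds at the other end of the support.
\end{lemma}

\begin{proof}
Interpolation gives $r>\kappa$. Let $C$ be the Chebyshev polynomial of degree $\lfloor\kappa/2\rfloor$ for $[t_i,t_r]$. It is bounded by $1$ on this interval, and
\[|C(t_1)|\ge\tfrac12\Bigl(1+2\sqrt{(t_i-t_1)/T}\Bigr)^{\lfloor\kappa/2\rfloor}.\]
Orthogonality to $C(t)\prod_{1<l<i}(t-t_l)$ gives $|C(t_1)|\le k^{O(i)}$. Take logarithms.
\end{proof}

\begin{theorem}\label{sparse}
\begin{enumerate}
\item[(a)] There is no $k^{1-\eta}$-sparse marking.
\item[(b)] In Theorem~\ref{law}, the function $\lambda_{\rm in}$ is constant on $S$. If the system is a marking, so is $\lambda_{\rm out}$.
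\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ be a counterexample, with weight $\Omega$. In case (b), let $\lambda$ be the nonconstant function in question. Its sign determines the type of a mark. In case (a) put $\chi=1$. For a word $v$ of length at most $2h$, define
\[\nu_v(t)=\sum_{\text{marks of $S$ with time $t$}}s\sigma\,\Omega(p)\binom pv .\]

\smallskip\noindent{\bf Step 1: every $\nu_v$ is zero.}
Otherwise Lemma~\ref{edge} applies to it. At each end of its support there are then $h$ times in an interval of length $\lesssim h^2T/k^2$. In case (a) this gives $hk^{1-\eta}\lesssim h^2n/k^2$, that is, $k^{4/5+2\eta}\lesssim h$, which is false.

In case (b), put $k'=\kappa/\log^4k$. By Lemma~\ref{edge} there are $\lfloor\kappa/\log^2k\rfloor$ times of $S$ within $T/10$ of each end. We claim that near each end the curve has a chord of slope at most $1/k'$ in absolute value, on an arc where $t$ and $\lambda$ are monotone.

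Indeed, keep a fixed proportion of these marks which lie on one such arc, belong to one word, have one type, and have neighbours of one type. For them, $|\lambda|$ differs by a constant from the distance $\gamma\ge0$ between the positions of the mark and of its neighbour. Two successive marks kept, with distances $\gamma$ and $\gamma'$, are at least $\max(1,\min(\gamma,\gamma'))$ apart. If all their chords had slope greater than $1/k'$ in absolute value, the monotone quantity $\gamma+1$ would change by a factor at least $1+1/(2k')$ at each step. It would then exceed $n$. The claim follows.

If the curve is a line, its slope is nonzero and at most $1/k'$ in absolute value. Its integer points are then at least $k'$ apart in time, and we conclude as in case (a).

If it is a parabola, parametrize it by polynomials $t(\theta),\lambda(\theta)$ of degree at most $2$, where $\theta$ is a rational linear form in $t$ and $\lambda$. Let $V$ be the maximum of $|t'|$ on the part with $t\in[t_1,t_r]$. The two chords give parameters $\theta_1,\theta_2$ in this part with $|\lambda'(\theta_i)|\le V/k'$ and $|\theta_1-\theta_2|\ge4T/(5V)$. The quantity $A=|t'\lambda''-t''\lambda'|$ is a nonzero constant, and
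\[A|\theta_1-\theta_2|=|t'(\theta_1)\lambda'(\theta_2)-t'(\theta_2)\lambda'(\theta_1)|\le2V^2/k'.\]
So $A=O(V^3/(k'T))$.

Since $t'^2$ is an affine function of $t$, we have $|t'|\ge V/2$ above one half of $[t_1,t_r]$. Three integer points on one branch above this half, with times in an interval of length $w$, span a triangle of area at least $1/2$ and at most $A(2w/V)^3$. Hence intervals of length $(k'T)^{1/3}$ in this half contain $O(1)$ times of $S$. At the corresponding end we get $h(k'T)^{1/3}\lesssim h^2T/k^2$. As $T\le2n$, this gives $k^{13/15}\lesssim h$, which is false.

\smallskip\noindent{\bf Step 2: counting sign changes.}
By Step 1, the sum of $s\sigma\Omega G$ over the marks of any one time vanishes for all $G\in\V_{2h}$. In case (b) we can separate the two types by multiplying by $\chi$ and a quadratic polynomial in $\lambda$. So $S$ splits into pairs, each consisting of a mark of $x$ and a mark of $y$ of the same time and type, with $h$-binomially equivalent points. The prefixes at their positions are then equivalent as well.

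Let $j\ge h$ be largest such that all these pairs are $j$-binomially equivalent. By \eqref{nocut} and Lemma~\ref{rank}(a), $j<k-\kappa$. Choose $G\in\V_{j+1}$ whose difference $\Delta$ between the two points of a pair is not always zero. By (P2), $\Delta$ may equally be computed at the two prefixes.

The factors of $x$ and $y$ between two successive pairs are $j$-binomially equivalent. If they are equal, then $\Delta$ does not change, again by (P2). If they differ, they are longer than $h^2/6$. Thus $\Delta$, as a function of the position, changes $O(n/h^2)=o(d)$ times.

Let $\theta$ be as above for a parabola, and let $\theta=t$ otherwise. It has the same value at the two marks of a pair, by Theorem~\ref{law}(a). The $\theta$-axis splits into $O(1)$ intervals on each of which the type is constant and the position is monotone. Hence there is a rational polynomial $R$ of degree $o(d)$ with $R(\theta)\sigma\Delta>0$ at every pair where $\Delta\ne0$. On $S$, the product $\Omega\chi^2R(\theta)$ is given by a function of degree at most $h$. Multiply it by $G$ and apply (M2) or Lemma~\ref{boundary}(a). We obtain
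\[\sum_{\text{pairs}}\Omega^2\chi^2R(\theta)\,\sigma\Delta=0,\]
although the sum is positive.
\end{proof}

\begin{corollary}\label{moves}
Let $M$ be a marking.
\begin{enumerate}
\item[(a)] If $|M|\lesssim n/d$, then $M$ has a restriction on which the distances to the preceding mark of $M$ and to the next mark of $M$ are both constant.
\item[(b)] Let $|u|=O(k)$. Suppose the $u$-classes consist of consecutive marks and there are $\lesssim n/d$ runs. Then there is a marking consisting only of first marks of runs, or only of last marks. It is a restriction of $M$ or of its $u$-boundary.
\end{enumerate}
\end{corollary}

\begin{proof}
Item (a) follows from Theorems~\ref{law} and~\ref{sparse}. For (b), by Lemma~\ref{boundary}(c) we may assume that Theorem~\ref{law} applies to the boundary. A restriction with constant $\lambda_{\rm in}$ has only one type, and Lemma~\ref{boundary}(b) applies.
\end{proof}

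\section{Proof of the Main Theorem}\label{sec:proof}

A marking is {\it aligned in degree $j$} if there is a nonempty word $u$ such that the prefixes $g,g'$ of any two marks satisfy
\[g'\sim_j g\,u^{(|g'|-|g|)/|u|}.\]
In that case $u$ can be replaced by the factor between any two distinct marks of one word, or by its primitive root. We first show that alignment can be forced.

\begin{theorem}\label{aligned}
Let $M$ be a marking with $N\lesssim n/d$ marks, and let $jN/k\lesssim d$. Then some restriction of $M$ is aligned in degree $j$.
\end{theorem}

\begin{proof}
\noindent{\bf Step 1: passing to irreducible curves.}
Consider the $k^{O(1)}$ series $gu^{l/|u|}$, where $g$ is a prefix and $u$ a nonempty factor of $x$ or $y$, and $l$ is an integer with $|l|\le n$. For each $1\le i\le j$, choose $z_i\in\V_i$ of size $O(i)$ which separates any two of them that are not $i$-binomially equivalent. A suitable integer combination of $k^{O(1)}$ binomial coefficients, with coefficients $k^{O(1)}$, will do.

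By Lemma~\ref{rank}(b) there is an integer $\delta\lesssim N/k$ with $\rk_JM\le J\delta/4$ for all $J\ge1$. The monomials $t^\alpha z_i^\beta$ with $\alpha\le i\delta$ and $\beta\le\delta$ number more than $i\delta^2$. On $M$ they span a space of dimension at most $i\delta^2/2$. By Siegel's lemma they satisfy an integer relation with coefficients $k^{O(i\delta)}$. By Gelfond's inequality \cite[Section 1.6]{BG}, every factor of this relation in $\ints[t,z_i]$ also has coefficients $k^{O(i\delta)}$. So each factor is a small function.

For $i=1,\ldots,j$ in turn, take a minimal set of irreducible factors whose zeros cover the current marks. If there are at least two, restrict by the product of all but one. The omitted factor can be chosen so that at most half of the marks remain. There are only $O(\log k)$ such restrictions in all. We may therefore assume that for each $i\le j$ the points $(t,z_i)$ of $M$ lie on an irreducible curve $q_i=0$ of bidegree at most $(i\delta,\delta)$.

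Suppose, for a contradiction, that $M$ is not aligned in degree $j$. Let $i\ge1$ be the least degree in which it is not aligned.

\smallskip\noindent{\bf Step 2: marks followed by a given word are nearly independent.}
Let $u$ be a nonempty word. Let $Y\neq\emptyset$ be a set of marks from each of which the factor $u$ leads to another mark. We claim that
\begin{equation}\label{indep}
\rk_{6j\delta}Y\ge|Y|/2.
\end{equation}
Fix the prefix $g_0$ of a mark, and put $R(t)=z_i(g_0u^{(t-|g_0|)/|u|})$ and $\zeta=z_i-R(t)$. The marking is aligned with $u$ in degree $i-1$. By (P2), this gives $\zeta(gu)=\zeta(g)$ at every mark. Put $q(t,\zeta)=q_i(t,\zeta+R(t))$. Then the points $(t,\zeta)$ of $Y$ are common zeros of the irreducible polynomials $q(t,\zeta)$ and $q(t+|u|,\zeta)$.

If these are proportional, then $q$ does not depend on $t$. As $\zeta(g_0)=0$, we get $\zeta=0$ on $M$. By the choice of $z_i$, the marking is then aligned in degree $i$, which it is not.

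So the two polynomials are coprime. They have the same bidegree $(\alpha,\beta)\le(2i\delta,\delta)$. Polynomials of bidegree $(2\alpha,2\beta)$ take arbitrary values on their common zeros. This follows from the Koszul resolution on ${\mathbb P}^1\times{\mathbb P}^1$, because $H^1({\mathcal O}(\alpha,\beta))=H^2({\mathcal O})=0$. At most two marks of $Y$ have the same time, and \eqref{indep} follows. This inequality remains valid in all restrictions of $M$.

\smallskip\noindent{\bf Step 3: few marks have two close neighbours.}
Let $M'$ be a restriction of $M$, and let $E_0$ be the set of its marks whose two neighbours in $M'$ are both within distance $\ell=\lceil k^{1-\eta}\rceil$. We claim that
\begin{equation}\label{few}
|E_0|\lesssim k^{-\eta}|M'|.
\end{equation}

Let $\emptyset\ne E\subseteq E_0$. Choose $J=20^l\cdot2\ell\le2\mu\ell$ with $\rk_{20J}E\le\mu\rk_JE$. Let $W^-$ and $W^+$ consist of the restrictions to $E$ of $F_G$ and of $F_G+\omega G$, for $G\in\V_J$, where $\omega$ and $F_G$ belong to $M'$. Their sum contains $\omega\V_J|E$. So one of them, say $W$, has dimension at least $\frac12\rk_JE$.

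By (M1), an element of $W$ is a function of degree at most $2J$ of the prefix $g$ of the mark. It is also such a function of the prefix $g'$ of a neighbour: the preceding one for $W^-$, and the next one for $W^+$. Let $A$ and $A'$ be the spaces of functions on $E$ of degree at most $J$ in $g$ and in $g'$. Then
\[\dim WA\le2\mu\dim W,\qquad\dim WA'\le\rk_{3J}M'\lesssim k^{-\eta}|M'|.\]
Take $X\subseteq W$ from Lemma~\ref{petridis}, and take $\xi\in X$ whose support contains that of every element of $X$.

Every function on the words of length at most $\ell$ is the restriction of an element of $\V_\ell$, since the matrix of binomial coefficients is triangular. By (P2), the space $AA'$ therefore contains the product of $\V_{6j\delta}|E$ with the indicator that the factor between the mark and its neighbour is a given word. By \eqref{indep},
\[\tfrac12\,|\operatorname{supp}\xi|\le\dim\xi AA'\le\dim XAA'\lesssim k^{-\eta}|M'|.\]
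Removing the support of $\xi$ from $E$ at least halves the dimension of $W$. There are $O(\log k)$ choices of $J$ and of the sign, and none of the corresponding dimensions increases when $E$ shrinks. So $O(\log^2k)$ removals exhaust $E_0$, and \eqref{few} follows.

\smallskip\noindent{\bf Step 4.}
Apply Corollary~\ref{moves}(a) repeatedly, starting from $M$. If one of the two constant distances exceeds $\ell$, the new marking is $k^{1-\eta}$-sparse, contrary to Theorem~\ref{sparse}(a). Otherwise \eqref{few} shows that the number of marks drops by a factor $k^{\eta-o(1)}$. This cannot happen $\lceil3/\eta\rceil$ times.
\end{proof}

We use the theorem of Fine and Wilf \cite[Chapter 1]{Lot}: a word with periods $p$ and $q$ and length at least $p+q$ has period $\gcd(p,q)$.

\begin{proof}[Proof of Theorem~\ref{main}]
For $\tau=d,\ dk^\eta,\ dk^{2\eta},\ldots$ we construct a $\tau$-sparse marking $M$. After boundedly many steps $\tau\ge k^{1-\eta}$, which contradicts Theorem~\ref{sparse}(a).

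Along with $M$ we keep a set $U$ of $O(1)$ primitive words of length $O(\tau)$, and a set $\C$ of positions with $M=\{m\in\C:\omega(g(m))\ne0\}$. They will satisfy the following conditions for every primitive word $v$.
\begin{enumerate}
\item[(I1)] If $v$ is conjugate to a word of $U$, each $v$-class has $O(1)$ marks.
\item[(I2)] Otherwise, in any occurrence of a factor of $v^\infty$, the set $\C$ has period $|v|$, apart from $O(|v|+\tau)$ positions at either end.
\end{enumerate}
These conditions are preserved by restriction. They imply that each $v$-class contains $O(1)$ runs. Indeed, in case (I2) the two end zones of a class contain $O(1)$ of its marks. Between them, the positions of the right phase are either all in $\C$ or all outside it, so they contribute at most one run.

\smallskip\noindent{\bf The first marking.}
Take the marking of Lemma~\ref{pattern}, and let $\C$ be the set of occurrences of $P$. It satisfies (I2) for $\tau=d$ and every $v$. Let $u$ be the prefix of $P$ whose length is the least period of $P$. It is primitive.

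Distinct occurrences of $P$ are at least $|u|$ apart. If they are at most $d-|u|$ apart, the factor between them is a power of $u$. Whenever this factor is a power of $u$, the word $P$ also occurs after each intermediate copy of $u$. So each $u$-class consists of consecutive marks and is a single run, and different classes are at least $d/2$ apart.

Corollary~\ref{moves}(b) gives a $d$-sparse marking with at most one mark in each class. Put $U=\{u\}$. If a power of a conjugate $v$ of $u$ leads from one occurrence of $P$ to another, then $P$ is a prefix of $v^\infty$, and so $v=u$. This proves (I1).

\smallskip\noindent{\bf Updating $\C$.}
The following applies to every use of Corollary~\ref{moves}(b), with $u$ added to $U$. If the new marking is a restriction of the old one, keep $\C$.

If it consists of entries of the boundary, delete from $\C$ each position which is reached from another position of $\C$ by the factor $u^e$. By the definitions of $e$ and of runs, an old mark with $\omega(gu^{-e})\ne0$ is first in its run exactly when it is not deleted. For exits, delete the positions from which $u^e$ leads to a position of $\C$. In both cases the new marks are exactly the remaining positions at which the new weight is nonzero.

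To check (I2), let $v$ be primitive and not conjugate to any word of $U$. If $e|u|\ge|u|+|v|$, then $u^e$ is not a factor of $v^\infty$, and deletions occur only within $|u|+|v|$ of an end. Otherwise each deletion depends only on the letters and on $\C$ within distance $|u|+|v|$. In both cases (I2) persists.

\smallskip\noindent{\bf The inductive step.}
Let $d\le\tau<k^{1-\eta}$. Put $\tau'=\tau k^\eta$ and $j=\lceil\sqrt{12\tau'}\rceil$. The marking has $N=O(n/\tau)$ marks, and
\[\frac{jN}{k}=O\Bigl(\frac{k^{\eta/2}\,n}{k\sqrt d}\Bigr)=O(k^{4/5-5\eta/2}).\]
By Theorem~\ref{aligned} we may assume that it is aligned in degree $j$. If no two marks of one word are within distance $\tau'$, we are done. Otherwise let $u$ be the primitive root of the factor between two such marks. Then $|u|\le\tau'\le k$, and the marking is aligned with $u$.

Consider a mark, or a position lying between two marks of one $u$-class at a multiple of $|u|$ from them. Let $w$ be a factor of length at most $\tau'$ which leads from it to a mark. Alignment gives $wu\sim_juw$. By \eqref{KR} we have $wu=uw$, so $w$ is a power of $u$. Hence each $u$-class consists of consecutive marks, and different classes are more than $\tau'$ apart.

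Each class contains $O(1)$ runs, so Corollary~\ref{moves}(b) gives a $\tau'$-sparse marking with $O(1)$ marks in each class. Add $u$ to $U$ and update $\C$. If a power of a conjugate $v$ of $u$ leads from one mark to another, then alignment gives $v\sim_ju$, and so $v=u$. Thus (I1) holds, and the induction is complete.
\end{proof}

\begin{remark}\label{uhrig}
Integrality cannot be dispensed with. The series $(1+a)^\tau$ and $(1+b)^\tau$ make sense for real $\tau$. Put
\[\tau_i=\frac{\sin\bigl((2i-1)\pi/(2k+2)\bigr)}{\sin\bigl(\pi/(2k+2)\bigr)}\ge1\qquad(1\le i\le k+1).\]
Then $a^{\tau_1}b^{\tau_2}a^{\tau_3}\cdots\sim_k b^{\tau_1}a^{\tau_2}b^{\tau_3}\cdots$, and the total length is $O(k^2)$. This is a restatement of the universality of Uhrig's pulse sequences in quantum control \cite{Uhr}, proved by Yang and Liu \cite{YL}. For $k=1$ and $k=2$ the exponents are integers, and one obtains the Thue--Morse pairs $ab\sim_1ba$ and $abba\sim_2baab$. In general the points $(t,\lambda)$ of this example lie on ellipses, which are the curves excluded by the last item of Theorem~\ref{points}.
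\end{remark}

\begin{remark}
The exponent $11/5$ comes from two requirements. Up to arbitrarily small powers of $k$, Theorem~\ref{sparse} needs $dn\le k^3$, and the inductive step needs $n\le kd^{3/2}$. There is no reason to think that it is optimal.
\end{remark}

\begin{problem}
Is $k(n)=n^{o(1)}$?
\end{problem}

\end{document}
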